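# Fundamental Fourier coefficients of paramodular forms of arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every level and every scalar or vector weight, we determine the paramodular cusp forms whose fundamental Fourier coefficients all vanish. Every other cusp form has non-zero coefficients at $X/(\log X)^{3-2\sqrt2+o(1)}$ or more fundamental discriminants of size $X$, with prescribed congruence conditions. The count is new even in level one.

## 1. Introduction

For $N\ge1$ let
$$K(N)=\mathrm{Sp}_4(\mathbb Q)\cap\begin{pmatrix}\mathbb Z&N\mathbb Z&\mathbb Z&\mathbb Z\\ \mathbb Z&\mathbb Z&\mathbb Z&N^{-1}\mathbb Z\\ \mathbb Z&N\mathbb Z&\mathbb Z&\mathbb Z\\ N\mathbb Z&N\mathbb Z&N\mathbb Z&\mathbb Z\end{pmatrix}.$$
Let $k\ge2$ and $j\ge0$. Let $\rho=\det^k\otimes\,\mathrm{Sym}^j$ act on homogeneous polynomials of degree $j$ in a row vector $x$ by $(\rho(g)P)(x)=\det(g)^kP(xg)$. Put $(F|g)(Z)=\rho(CZ+D)^{-1}F(gZ)$, and let $S_{k,j}(N)$ be the space of cusp forms fixed by $K(N)$. The scalar case is $j=0$.

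Such a form has an expansion
$$F\begin{pmatrix}\tau&z\\ z&\tau'\end{pmatrix}=\sum_{T>0,\ N\mid m}a(F,T)\,e(n\tau+rz+m\tau'),\qquad T=[n,r,m]=\begin{pmatrix}n&r/2\\ r/2&m\end{pmatrix}.$$
A coefficient is *fundamental* if $\operatorname{disc}T=r^2-4nm$ is a fundamental discriminant. Write $a_0(F,T)$ for the value of the polynomial $a(F,T)$ at $(0,1)$. If $j=0$, then $a_0=a$.

### Previous results

Marzec [Ma] proved that $F\neq0$ has infinitely many non-zero fundamental coefficients if $j=0$, $N$ is odd and square-free, and $F$ is an eigenform of the Hecke operators and the Fricke involution. I know of no extension to general paramodular level.

More is known for $\mathrm{Sp}_4(\mathbb Z)$ and the groups $\Gamma_0^{(2)}(N)$, starting with Saha [Sa] and Saha–Schmidt [SS]. Under suitable hypotheses on $F$, the number of fundamental discriminants up to $X$ that carry a non-zero coefficient is:

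* $\gg X^{5/8-\varepsilon}$ for vector-valued forms, by Böcherer–Das [BD] in level one and Anamby–Das [AD] in odd level;
* $\gg X^{1-\varepsilon}$ for scalar forms of odd square-free level, by Jääsaari–Lester–Saha [JLS].

Das–Sarkar [DS] recently extended the bound $X^{1-\varepsilon}$ to level one in every even degree, and to forms of half-integral weight and arbitrary level.

### New results

For $p^2\mid N$ there is the level-raising map of Roberts and Schmidt [RS1, RS2],
$$\eta_p:S_{k,j}(N/p^2)\to S_{k,j}(N),\qquad \eta_pG=G|\operatorname{diag}(1,p,1,p^{-1}).$$
For $j=0$ this is a multiple of $G(\tau,pz,p^2\tau')$. Put
$$\mathcal O=\sum_{p^2\mid N}\eta_pS_{k,j}(N/p^2),\qquad \theta=3-2\sqrt2=0.1715\ldots$$

**Theorem A.** *Let $N\geq 1$ be arbitrary and let $F\in S_{k,j}(N)$.*

1. *All fundamental coefficients of $F$ vanish if and only if $F\in\mathcal O$.*
2. *Suppose $F\notin\mathcal O$. Let $D_0<0$ be a fundamental discriminant such that every prime dividing $N$ splits in $\mathbb Q(\sqrt{D_0})$. Let $M\ge1$ and $\varepsilon>0$. For all large $X$, there are at least $X(\log X)^{-\theta-\varepsilon}$ fundamental discriminants $D\equiv D_0\pmod M$ with $X\le -D\le2X$ for which some $T$ of discriminant $D$ satisfies*
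$$|a_0(F,T)|\ge|D|^{k/2-3/4}(\log|D|)^{1/25}.$$

No eigenform hypothesis is made. Part 2 applies to every non-zero form of square-free level. It also applies to every newform of every level, because newforms are orthogonal to $\mathcal O$. This includes all the weight 2 forms in the paramodular conjecture.

The splitting condition is necessary for discriminants prime to $N$, since $\operatorname{disc}T\equiv r^2\pmod{4N}$. We do not obtain a positive proportion of discriminants, and [JLS] find larger coefficients on their thinner set.

The count comes from the following result. All $L$-functions are normalised to have centre $1/2$.

**Theorem B.** *Let $f_1,\dots,f_I$ be distinct normalised elliptic newforms of even weight and trivial character. Let $Q$ be divisible by $8$ times each level, and let $a\equiv1\pmod 4$ be prime to $Q$. Let $\mathcal D$ be the set of positive square-free $d\equiv a\pmod Q$. Assume that $f_i\otimes\chi_d$ has root number $+1$ for all $i$ and all $d\in\mathcal D$, and put $L_i(d)=L(\frac12,f_i\otimes\chi_d)$. For $\varepsilon>0$ and all large $X$, at least $X(\log X)^{-\theta-\varepsilon}$ elements $d\in\mathcal D\cap[X,2X]$ satisfy*
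$$L_1(d)\ge(\log X)^{1/12}\Big(1+\sum_{i\ge2}L_i(d)\Big).$$

Even for $I=1$, the best non-vanishing bound I know that holds for every newform is $\gg X/\log X$, due to Ono–Skinner [OS]. Ono [On] saves a power of $\log X$ under a hypothesis modulo 2. For elliptic curves over $\mathbb Q$, much stronger non-vanishing results have been announced [OA]. Theorem A requires arbitrary weights and linear combinations of eigenforms.

Sections 2 and 3 deduce Theorem A from Theorem B. Sections 4–6 prove Theorem B.

## 2. A coefficient prime to the index

Let $e_1,\dots,e_4$ be the standard basis, with $\langle e_1,e_3\rangle=\langle e_2,e_4\rangle=1$. The group $K(N)$ preserves $\Lambda_1\oplus\Lambda_2$, where $\Lambda_1=\mathbb Ze_1+\mathbb Ze_3$ and $\Lambda_2=\mathbb Ze_2+\mathbb ZNe_4$. It contains $H_N=\mathrm{SL}(\Lambda_1)\times\mathrm{SL}(\Lambda_2)$.

For primitive $a\in\Lambda_1$ and $b\in\Lambda_2$ put
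$$t_{a,b}(c)x=x+c\langle a,x\rangle b+c\langle b,x\rangle a.$$
For fixed $c$, these maps are all $H_N$-conjugate to $t(c)=t_{e_1,e_2}(c)$, which is the translation $z\mapsto z+c$.

**Lemma 2.1.** *$K(N)$ is generated by $H_N$ and $t(1)$.*

*Proof.* Let $g\in K(N)$. We multiply $g$ on the left by elements of the generated group.

Using $H_N$, arrange that $ge_1=x_1e_1+x_2e_2$. Since $\langle ge_1,ge_3\rangle=1$, we have $(x_1,Nx_2)=1$. Applying $t_{e_3,Ne_4}(1)$ gives $(x_1e_1-Nx_2e_3)+(x_2e_2-x_1Ne_4)$. Both components are primitive, so $H_N$ moves this vector to $e_1+e_2$. Then $t_{e_3,e_2}(1)$ moves it to $e_1$.

Now $ge_1=e_1$, so $ge_3=e_3+y_1e_1+y_2b$ with $b\in\Lambda_2$ primitive. After applying $t_{e_1,b}(-y_2)$, the map $g$ preserves $\Lambda_1$, and hence $\Lambda_2$. So it lies in $H_N$. ∎

The next lemma is a global analogue of the $\eta$-principle of [RS1].

**Lemma 2.2.** *Let $0\ne F\in S_{k,j}(N)$ and let $p$ be prime. If $a(F,[n,r,m])=0$ whenever $p\nmid r$, then $p^2\mid N$ and $F\in\eta_pS_{k,j}(N/p^2)$.*

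*Proof.* The form $F$ is fixed by $t(1/p)$, and hence by $t_{e_3,e_2}(-1/p)$ and $t_{e_1,Ne_4}(-1/p)$. These two elements are $\operatorname{diag}(A_i,{}^tA_i^{-1})$ with
$$A_1=\begin{pmatrix}1&0\\ 1/p&1\end{pmatrix},\qquad A_2=\begin{pmatrix}1&N/p\\ 0&1\end{pmatrix}.$$
So the lattice spanned by $\{T:a(F,T)\ne0\}$ is stable under $T\mapsto{}^tA_iTA_i$. It has rank 3, because $A_1,A_2$ generate a Zariski dense subgroup of $\mathrm{SL}_2$ and $\mathrm{Sym}^2$ is irreducible. The trace $(2+N/p^2)^2-1$ of $A_1A_2$ on this lattice is therefore an integer. Thus $p^2\mid N$.

The form $F|\operatorname{diag}(1,p^{-1},1,p)$ is fixed by $H_{N/p^2}$ and $t(1)$. By Lemma 2.1 it lies in $S_{k,j}(N/p^2)$. ∎

**Lemma 2.3.** *If $F\notin\mathcal O$, then $a(F,[n,r,m])\ne0$ for some $[n,r,m]$ with $(r,N)=1$ and $(n,r,m)=1$.*

*Proof.* The first step is modelled on Carlton's proof of the Atkin–Lehner lemma [Ca]. The second follows Yamana [Ya].

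*Step 1.* Consider the space of cusp forms of weight $\rho$ for all congruence subgroups. By strong approximation, the action of $\mathrm{Sp}_4(\mathbb Q)$ extends to a smooth action of $\mathrm{Sp}_4(\mathbb A_f)$. This action is unitary for the normalised Petersson product. The space $S_{k,j}(N)$ consists of the vectors fixed by all the local paramodular groups $K_p$.

For $p\mid N$, let $\pi_p$ and $\Pi_p$ be the orthogonal projections given by averaging over $K_p$ and over $t(p^{-1}\mathbb Z_p)$ respectively. Operators at different primes commute. On forms of period 1 in $z$, the operator $\Pi_p$ keeps exactly the terms with $p\mid r$. Hence
$$F^*=\prod_{p\mid N}(1-\Pi_p)F$$
is the part of $F$ with $(r,N)=1$.

The operators $B_p=\pi_p(1-\Pi_p)$ on $S_{k,j}(N)$ commute and are self-adjoint. They satisfy $\langle B_pG,G\rangle=\|(1-\Pi_p)G\|^2$, so $\ker B_p\subset\mathcal O$ by Lemma 2.2.

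If $F^*=0$, then $\prod_pB_pF=0$. Simultaneous diagonalisation would give $F\in\sum_p\ker B_p\subset\mathcal O$. So $F^*\ne0$.

*Step 2.* Embed $\mathrm{SL}_2$ through its action on $e_1,e_3$. For $p\mid N$, the upper triangular matrices in $\mathrm{SL}_2(\mathbb Z_p)$ lie in $K_p$ and normalise $t(p^{-1}\mathbb Z_p)$, so they fix $F^*$. The form $F^*$ is also fixed by an open subgroup, and by $K_p$ for $p\nmid N$. Hence it is fixed by $\Gamma_0(L)\subset \mathrm{SL}_2(\mathbb Z)$ for some power $L$ of $N$.

Let $\phi$ be a non-zero Fourier–Jacobi coefficient of $F^*$, of index $m$. For $\gamma=\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)\in\Gamma_0(L)$,
$$\phi\Big(\gamma\tau,\frac z{c\tau+d}\Big)e\Big(\frac{-mcz^2}{c\tau+d}\Big)=\rho\begin{pmatrix}c\tau+d&cz\\ 0&1\end{pmatrix}\phi(\tau,z).$$
Let $g(\tau)z^\nu$ be the first non-zero Taylor term of $\phi$ at $z=0$. Then
$$g(\gamma\tau)=(c\tau+d)^\nu\rho(\operatorname{diag}(c\tau+d,1))g(\tau).$$
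So the coordinates of $g$ in the monomial basis are modular forms on $\Gamma_0(L)$. They are cuspidal because $F^*$ is.

A non-zero cusp form on $\Gamma_0(L)$ has a non-zero coefficient at some $n$ prime to $m'$, whenever $(m',L)=1$ [Mi, Theorem 4.6.8]. Take $m'$ to be the largest divisor of $m$ prime to $N$. We obtain $a(F,[n,r,m])\ne0$ with $(n,m')=(r,N)=1$. This forces $(n,r,m)=1$. ∎

The automorphy factors of the Jacobi group have bottom row $(0,1)$. Therefore, exactly as in the scalar case [EZ, Theorem 6.1],
$$\phi_m(\tau,z)=\sum_{n,r}a_0(F,[n,r,m])\,e(n\tau+rz)$$
lies in the space $J^{\rm cusp}_{k,m}$ of Jacobi cusp forms of level one.

**Proposition 2.4.** *Let $F\notin\mathcal O$ and $R\ge1$. There is a $q\geq1$ prime to $R$ such that $\phi_{Nq}$ has a non-zero coefficient with $(r,Nq)=1$.*

*Proof.* Take $T=[n,r,Nm_1]$ from Lemma 2.3. Its discriminant $\Delta$ is prime to $N$. We may assume $N\Delta\mid R$.

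If $(Nb,d)=1$, choose $A\in\mathrm{SL}_2(\mathbb Z)$ with second column ${}^t(Nb,d)$. Then $\operatorname{diag}(A,{}^tA^{-1})\in K(N)$. For $T'={}^tATA$ this gives $a(F,T')=\rho({}^tA)a(F,T)$, and so
$$a_0(F,T')=a(F,T)(Nb,d).$$
The lower right entry of $T'$ is $Nq$, where $q=Nnb^2+rbd+m_1d^2$.

For each prime $p\mid R$, choose $(b,d)$ modulo $p$ with $p\nmid q$. If $p\nmid N$, this is possible because $T$ is primitive. If $p\mid N$, it is possible with $d\equiv1$, because $p\nmid r$.

Fix $b\ne0$ in the chosen classes. Infinitely many $d$ in the chosen classes are prime to $Nb$, and all but finitely many satisfy $a(F,T)(Nb,d)\ne0$. Finally, $\operatorname{disc}T'=\Delta$ is prime to $Nq$. Hence $T'=[n',r',Nq]$ has $(r',Nq)=1$. ∎

## 3. Theorem B implies Theorem A

The coefficients of $\eta_pG$ are supported on matrices $[n,pr,p^2m]$, which are never fundamental. So it suffices to prove part 2. We use two published results, valid for all $k\ge2$ and $m\ge1$.

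* **Skoruppa–Zagier [SZ].** The space $J^{\rm cusp}_{k,m}$ is the sum of the spaces $J^{\rm cusp,new}_{k,m/lc^2}|V_lU_c$ with $lc^2\mid m$. As a Hecke module, $J^{\rm cusp,new}_{k,m}$ is isomorphic to the span of the newforms of weight $2k-2$ on $\Gamma_0(m)$ with root number $-1$.
* **Gross–Kohnen–Zagier [GKZ, §II.4, Corollary 1].** Let $\psi$ be a new Jacobi eigenform of index $m$ corresponding to the newform $f$. There is a constant $C_\psi>0$ such that $|c_\psi(n,r)|^2=C_\psi|D|^{k-3/2}L(\frac12,f\otimes\chi_D)$ whenever $D=r^2-4nm<0$ is fundamental and prime to $m$.

Here $(\psi|U_c)(\tau,z)=\psi(\tau,cz)$, and $\psi|V_l$ has coefficients $\sum_{b\mid(n,r,l)}b^{k-1}c_\psi(nl/b^2,r/b)$.

Apply Proposition 2.4 with $R=8MND_0^2$, and put $m=Nq$. Decompose $\phi_m$ as above. The terms with $c>1$ have no coefficients with $(r,m)=1$. Hence
$$a_0(F,[n,r,m])=\sum_{i=1}^Ic_{\psi_i}(nm/m_i,r)\qquad\text{whenever }(r,m)=1.\tag{3.1}$$
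Here the $\psi_i$ are non-zero new eigenforms of index $m_i\mid m$, attached to distinct newforms $g_i$. Proposition 2.4 gives $I\ge1$.

The newforms $f_i=g_i\otimes\chi_{D_0}$ are distinct and have levels $m_iD_0^2$. Put $Q=qR$, and choose $a$ with $a\equiv1\pmod R$ and $aD_0\equiv1\pmod q$.

For $d\in\mathcal D$, the number $D=D_0d$ is a negative fundamental discriminant congruent to $D_0$ modulo $M$. Every prime dividing $m$ splits in $\mathbb Q(\sqrt D)$. Thus $D=r^2-4nm$ for some $n,r$ with $(r,m)=1$. Moreover, $f_i\otimes\chi_d=g_i\otimes\chi_D$ has root number $-\chi_D(-m_i)=1$.

For the $d$ supplied by Theorem B at scale $X/|D_0|$, equation (3.1) gives
$$\frac{|a_0(F,[n,r,m])|}{|D|^{k/2-3/4}}\ge\sqrt{C_{\psi_1}L_1(d)}-\sum_{i\ge2}\sqrt{C_{\psi_i}L_i(d)}\gg(\log X)^{1/24}.$$
This proves Theorem A. ∎

The idea of making one central value dominate the others is taken from [JLS].

## 4. Mean squares

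Paramodular forms no longer appear, and we reuse their letters.

Fix a newform $f$ of even weight $\kappa$, level $q_f$ and trivial character, with $8q_f\mid Q$. Its normalised eigenvalues $\lambda(n)$ are real, and $|\lambda(n)|\le\tau(n)$, the divisor function.

**Unless stated otherwise, $n,n_i,\ell$ are positive integers prime to $Q$, and $p$ is a prime not dividing $Q$.** We write $\langle s\rangle=1+|s|$. Implied constants may depend on the newforms, $Q$, $\varepsilon$ and fixed test functions.

We use the following standard facts (see [IK, Chapter 5]).

* The Dirichlet twists of $L(s,f)$ and the function $L(s,\mathrm{sym}^2f)$ are entire and satisfy the convexity bound.
* By the classical zero-free regions, $1/\zeta(s)$, $1/L(s,\mathrm{sym}^2f)$ and each of their derivatives are $\ll\langle s\rangle^\varepsilon$ on $\Re s\ge1$.
* We have $v(y):=\sum_{p\le y}\lambda(p)^2/p=\log\log y+O(1)$. For a different newform $f'$ with trivial character, $\sum_{p\le y}\lambda(p)\lambda_{f'}(p)/p=O(1)$.

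For $\epsilon\in\{0,\pm1\}$ and integers $m\ne0$, put
$$L_p(s,\epsilon)=(1-\epsilon\lambda(p)p^{-s}+\epsilon^2p^{-2s})^{-1},\qquad L(s,m)=\sum_n\lambda(n)\Big(\frac mn\Big)n^{-s}.$$
With the Euler factors at $Q$ removed, put
$$\mathcal Z(s_1,s_2)=\zeta(1+s_1+s_2)L(1+s_1+s_2,\mathrm{sym}^2f)L(1+2s_1,\mathrm{sym}^2f)L(1+2s_2,\mathrm{sym}^2f).$$
In the variables $x_i=p^{-1/2-s_i}$, the factor of $\mathcal Z$ at $p$ is $1+\mathcal Q_p$ plus terms of degree at least 4, where
$$\mathcal Q_p=\lambda(p)^2x_1x_2+\lambda(p^2)(x_1^2+x_2^2).$$

### 4.1. Windows

Fix a real even $w\in C_c^\infty((-1,1))$ with $\int w^2=1$, and write $w(x)=\int\hat w(\xi)e^{-i\xi x}d\xi$. Define
$$S(m;W)=\sum_n\frac{\lambda(n)}{\sqrt n}\Big(\frac mn\Big)W(\log n).$$
Let $S(m;u,t)$ be this sum for $W(x)=w(x-u)e^{-itx}$. It vanishes for $u\le-1$. For $m\neq0$,
$$S(m;u,t)=\int\hat w(\xi)e^{i\xi u}L(\tfrac12+it+i\xi,m)\,d\xi.\tag{4.1}$$

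Fourier inversion gives two identities. First, if $W$ is smooth and it and its derivatives are $O(e^{-x})$ as $x\to+\infty$, then
$$S(m;W)=\iint W^\sharp(u,t)S(m;u,t)\,du\,dt,\qquad W^\sharp(u,t)=\frac1{2\pi}\int W(x)w(x-u)e^{itx}dx.\tag{4.2}$$
Second, if $h$ is a Schwartz function, then
$$\int h(\xi)L(\tfrac12+it+i\xi,m)\,d\xi=\iint h^\flat(u',t')S(m;u',t+t')\,du'dt',\tag{4.3}$$
where $h^\flat(u',t')=\int h(t'+\xi)\hat w(\xi)e^{-i\xi u'}d\xi$.

If $h(\xi)e^{-i\xi u_0}$ lies in a bounded subset of Schwartz space, then $h^\flat(u',t')\ll_B\langle u'-u_0\rangle^{-B}\langle t'\rangle^{-B}$ for every $B$. The same holds in two variables.

With $d$ running over square-free integers of both signs, put
$$\|S(u,t)\|_M^2=\sum_{|d|\le M}|S(d;u,t)|^2,\qquad C(M)=\sup_{0<M'\le M}\ \sup_{u,t}\frac{\|S(u,t)\|_{M'}}{\sqrt{M'}\,\langle t\rangle^{34}}.$$
By (4.1) and convexity, $C(M)$ is finite. It is non-decreasing in $M$.

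### 4.2. Poisson summation

Write $\sum_{x\bmod n}(\frac xn)e(kx/n)=\epsilon_nG_k(n)$, where $\epsilon_n=1$ or $i$ according as $n\equiv1$ or $3\pmod4$. By [So, Lemma 2.3]:

* $G_k$ is multiplicative, and $|G_k(n)|\le n$;
* $G_0(n)=\varphi(n)$ if $n$ is a square, and $G_0(n)=0$ otherwise;
* $G_k(p)=(\frac kp)\sqrt p$, and $G_k(p^2)=-p$ if $p\,\|\,k$;
* $G_k(p^\nu)=0$ if $\nu\ge \operatorname{ord}_p(k)+2$.

Put $G_k^*(n)=G_k(n)/\sqrt n$. Fix an even Schwartz function $\Phi\ge0$ with $\Phi\ge1$ on $[-1,1]$, such that $\check\Phi(y)=\int\Phi(x)e(-xy)dx$ is supported in $[-e^{-2},e^{-2}]$. Poisson summation, with $k$ paired with $-k$, gives
$$\sum_{m\in\mathbb Z}\Phi\Big(\frac mM\Big)\Big(\frac mn\Big)=\frac Mn\sum_{k\in\mathbb Z}G_k(n)\check\Phi\Big(\frac{kM}n\Big).\tag{4.4}$$

Let $\mathbb X(p)$ be independent random variables, equal to $0$ with probability $1/p$ and otherwise equal to $\pm1$ with equal probability. Extend $\mathbb X$ completely multiplicatively, so that $\mathbb E\,\mathbb X(n)=G_0(n)/n$. Writing $\mathbb X$ in place of $m$ means replacing $(\frac mn)$ by $\mathbb X(n)$.

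**Lemma 4.1.** *Put $K=\ell e^{u_1+u_2}/M$. Then*
$$\begin{aligned}\sum_m\Phi\Big(\frac mM\Big)\Big(\frac m\ell\Big)S(m;u_1,t_1)S(m;u_2,t_2)={}&\check\Phi(0)M\,\mathbb E\big[\mathbb X(\ell)S(\mathbb X;u_1,t_1)S(\mathbb X;u_2,t_2)\big]\\&+O\big(C(K)^2\ell^{3/2}e^{(u_1+u_2)/2}\langle t_1\rangle^{35}\langle t_2\rangle^{35}\big).\end{aligned}$$

*Proof.* Apply (4.4) with $n=n_1n_2\ell$. The term $k=0$ is the main term. The other terms have $|k|\le K$. For these, write
$$w(y_1)w(y_2)e^{-(y_1+y_2)/2}\check\Phi(kK^{-1}e^{-y_1-y_2})=\iint h_k(\xi)e^{-i\xi\cdot y}d\xi.$$
The $h_k$ are entire and form a bounded subset of Schwartz space. The $k$-th term equals
$$\frac M{\sqrt\ell\,e^{(u_1+u_2)/2}}\iint h_k(\xi)e^{i\xi\cdot u}D_k(it_1+i\xi_1,it_2+i\xi_2)\,d\xi,\tag{4.5}$$
where $D_k$ is the continuation to $\Re s_i\ge0$ of
$$D_k(s_1,s_2)=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)G_k^*(n_1n_2\ell)}{n_1^{1/2+s_1}n_2^{1/2+s_2}}.$$
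To obtain this continuation, write $k=dc^2$ with $d$ square-free, and define $b_k$ by
$$D_k(s_1,s_2)=\frac{L(\frac12+s_1,d)L(\frac12+s_2,d)}{\mathcal Z(s_1,s_2)}\sum_{r_1,r_2}\frac{b_k(r_1,r_2)}{r_1^{s_1}r_2^{s_2}}.$$

Suppose $p\nmid c\ell$. The local factor of $D_k$ is $1+(\frac dp)\lambda(p)(x_1+x_2)$ if $p\nmid d$, and is $1-\mathcal Q_p$ if $p\mid d$. In both cases, division by the two local $L$-factors gives $1-\mathcal Q_p$ plus terms of degree at least 3. So the local factor of the last series is $1$ plus terms of degree at least 3. It has a coefficientwise majorant, independent of $d$, whose value at $s_1=s_2=0$ is $1+O(p^{-3/2})$.

Suppose $p\mid c\ell$. Then $|G_k^*(p^\nu)|\le p^{\nu/2}$, and $G_k^*(p^\nu)=0$ for $\nu>2\operatorname{ord}_p(c)+2$. This gives such a majorant with value $\ll p^{\operatorname{ord}_p(\ell)/2}(1+\operatorname{ord}_p c)^4$. Hence
$$\sum_{r_1,r_2}\sup_d|b_{dc^2}(r_1,r_2)|\ll\ell c^{1/2}.$$

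The function $h_k(\xi)/\mathcal Z(it_1+i\xi_1,it_2+i\xi_2)$ is $\langle t_1\rangle\langle t_2\rangle$ times an element of a bounded subset of Schwartz space. Fix $c,r_1,r_2$, apply (4.3) in both variables, and use Cauchy–Schwarz over $|d|\le K/c^2$. The sum over $k\neq0$ of the absolute values of the integrals in (4.5) is then
$$\ll\sum_{c\ge1}\ell c^{1/2}\,C(K)^2\frac K{c^2}\langle t_1\rangle^{35}\langle t_2\rangle^{35}.$$
Substituting the value of $K$ gives the error term. ∎

### 4.3. The main term

Put $\mathcal P_y(m)=\sum_{p\le y}\lambda(p)(\frac mp)p^{-1/2}$. Fix a smooth real function $\omega$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $g(x)=\omega(x)-\omega(x/2)$, which is supported in $[1,4]$. For $X\ge1$ define
$$W_H(x)=g\Big(\frac{\log X-x}H\Big),\qquad B_H(m)=S(m;W_H).$$

**Lemma 4.2.**

(a) *We have $\mathbb E|S(\mathbb X;u,t)|^2\ll\langle t\rangle^2$.*

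(b) *For $H\ge100$, $y\le e^H$ and $-5\le b\le5$,*
$$\mathbb E\big[B_H(\mathbb X)^2e^{b\mathcal P_y(\mathbb X)}\big]\ll He^{(b^2/2+2b)v(y)}.$$

*Proof.* Expanding each Euler factor gives, for $\Re s_i>1/2$,
$$\mathbb E\big[L(\tfrac12+s_1,\mathbb X)L(\tfrac12+s_2,\mathbb X)e^{b\mathcal P_y(\mathbb X)}\big]=\mathcal Z(s_1,s_2)\,\mathcal R(s_1,s_2),$$
where
$$\mathcal R(s_1,s_2)=\prod_p\Big(1+1_{p\le y}\frac{\lambda(p)^2}p\Big(\frac{b^2}2+bp^{-s_1}+bp^{-s_2}\Big)+O(p^{-6/5})\Big).$$
The product $\mathcal R$ is holomorphic, with the stated error terms, for $\Re s_i\ge-1/10$.

(a) We may assume $u>-1$. Take $b=0$ and put $\tilde w(s)=\int w(x)e^{sx}dx$. The expectation equals
$$\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}\tilde w(s_1)\tilde w(s_2)e^{u(s_1+s_2)}(\mathcal Z\mathcal R)(s_1+it,s_2-it)\,ds_1ds_2.$$
Move to $\Re s_2=1/20$, and then to $\Re s_1=-1/10$. The only pole is at $s_1=-s_2$. By convexity, both the residue and the new integral are $O(\langle t\rangle^2)$.

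(b) Put $\tilde g(s)=\int g(x)e^{-sx}dx$. The expectation equals
$$\frac1{(2\pi i)^2}\int_{(1/H)}\int_{(1/H)}H^2\tilde g(Hs_1)\tilde g(Hs_2)X^{s_1+s_2}(\mathcal Z\mathcal R)(s_1,s_2)\,ds_1ds_2.$$
For $|\Re s|\le2/H$ we have $\tilde g(Hs)\ll_B\langle Hs\rangle^{-B}$ and
$$\sum_{p\le y}\frac{|p^{-s}-1|}p\ll\sum_{p\le e^H}\frac{\min(1,|s|\log p)}p\ll1+\log\langle Hs\rangle.$$
So in this range
$$\frac{(\mathcal Z\mathcal R)(s_1,s_2)}{\zeta(1+s_1+s_2)}\ll e^{(b^2/2+2b)v(y)}(\langle Hs_1\rangle\langle Hs_2\rangle)^{O(1)}.$$
Move to $\Re s_1=-2/H$. The residue at $s_1=-s_2$ is a single integral of size $\ll He^{(b^2/2+2b)v(y)}$. On the new contour, $|X^{s_1+s_2}|\le1$ and $\zeta(1+s_1+s_2)\ll H\langle s_1\rangle\langle s_2\rangle$. So the double integral satisfies the same bound. ∎

### 4.4. Li's inequality at arbitrary level

The next estimate is due to Xiannan Li [Li], who proves it in level one and remarks that the method extends. We prove the version we need, using his device of inflating by squares of primes.

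**Proposition 4.3.** *We have $C(M)\ll1$.*

*Proof.* The Euler product gives
$$S(mp^2;u,t)=S(m;u,t)-\frac{\lambda(p)(\frac mp)}{p^{1/2+it}}S(m;u-\log p,t)+\frac{(\frac mp)^2}{p^{1+2it}}S(m;u-2\log p,t).\tag{4.6}$$

Let $P$ be large, and suppose first that $e^u\le MP^{1/4}$. Use (4.6) with $m=d$ and average over $P<p\le2P$. The integers $dp^2$ are distinct, so
$$\|S(u,t)\|_M^2\ll\frac{\log P}P\sum_m\Phi\Big(\frac m{4MP^2}\Big)|S(m;u,t)|^2+\frac{C(M)^2M\langle t\rangle^{68}}P.$$
Apply Lemma 4.1, in which now $K\le M$, and Lemma 4.2(a). We get
$$\|S(u,t)\|_M\ll\sqrt M\big(P\langle t\rangle+C(M)P^{-1/4}\langle t\rangle^{35}\big)\qquad(e^u\le MP^{1/4}).\tag{4.7}$$

Now let $u>\log M$ and $M/2<|d|\le M$. The twist of $f$ by the character of $\mathbb Q(\sqrt d)$ has conductor $\asymp d^2$. Its functional equation can be written
$$L(\tfrac12+s,d)=|d|^{-2s}\gamma_d(s)L(\tfrac12-s,d).$$
Here $\gamma_d$ includes the gamma factors and the Euler factors at $Q$. For $|\Re s|\le1/4$ it is holomorphic and $\ll\langle s\rangle$, uniformly in $d$.

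Insert this in (4.1), and apply (4.3) at $-t$ with
$$h(\xi)=\hat w(\xi)\gamma_d(it-i\xi)e^{i\xi(2\log|d|-u)}.$$
Shift the integral defining $h^\flat$ to $\Im\xi=\pm1/4$. With $u^*=2\log M-u<\log M$, this gives
$$|S(d;u,t)|\ll\langle t\rangle\iint e^{-|u'-u^*|/4}\langle t'\rangle^{-40}|S(d;u',t'-t)|\,du'dt'.$$
Apply Minkowski's inequality. Use (4.7) when $e^{u'}\le MP^{1/4}$, and the definition of $C(M)$ otherwise. The $\ell^2$-norm over $M/2<|d|\le M$ is then
$$\ll\sqrt M\big(P\langle t\rangle^2+C(M)P^{-1/16}\langle t\rangle^{36}\big).$$

By (4.7), this bound also holds for $u\le\log M$. Summing over dyadic ranges of $d$, it holds for $\|S(u,t)\|_M$ for all $u,t$.

Take $P=R^{16}\langle t\rangle^{32}$ with $R$ large. Then $C(M)\le c_0(R^{16}+C(M)/R)$, where $c_0$ is independent of $R$ and $M$. Since $C(M)$ is finite, a fixed $R\ge2c_0$ gives the result. ∎

We record a consequence. Let $W_d$ be functions as in (4.2), whose derivatives of order $0,\dots,36$ are $\ll\varpi(u)$ on $[u-1,u+1]$, uniformly in $d$ and $u$. Then $W_d^\sharp(u,t)\ll\varpi(u)\langle t\rangle^{-36}$. So (4.2), (4.6) and Proposition 4.3 give
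$$\Big(\sum_{|d|\le M}|S(dc^2;W_d)|^2\Big)^{1/2}\ll\tau(c)^2\sqrt M\int_{-1}^\infty\varpi(u)\,du.\tag{4.8}$$

## 5. The twisted first moment

This calculation is of a standard type (compare [RaS]). We include it because we need arbitrary levels and progressions.

Let $f$ be one of the forms in Theorem B. For $p\mid Q$, the value $\chi_d(p)$ is constant on $\mathcal D$. For $d\in\mathcal D$, the approximate functional equation therefore reads $L(\frac12,f\otimes\chi_d)=\mathcal A(d)$, where
$$\mathcal A(m)=\sum_n\frac{\lambda(n)}{\sqrt n}\Big(\frac mn\Big)V\Big(\frac nm\Big),$$
$$V(y)=\frac1{\pi i}\int_{(1)}\frac{\Gamma(\frac\kappa2+s)}{\Gamma(\frac\kappa2)}\Big(\frac{\sqrt{q_f}}{2\pi y}\Big)^s\prod_{p\mid Q}L_p(\tfrac12+s,f\otimes\chi_d)\frac{ds}s.$$
Contour shifts give a constant $V_0>0$ such that, for all $\nu\ge0$ and $B>0$,
$$(y\partial_y)^\nu(V(y)-V_0)\ll_\nu y^{1/4},\qquad(y\partial_y)^\nu V(y)\ll_{\nu,B}y^{-B}.\tag{5.1}$$

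Define $\mathbb Y$ like $\mathbb X$, but with $\mathbb P(\mathbb Y(p)=0)=1/(p+1)$. Let $\mathbb E_f$ denote expectation after the law of each $\mathbb Y(p)$ is reweighted in proportion to $L_p(\frac12,\mathbb Y(p))>0$. The variables remain independent, and
$$\mathbb E_f\mathbb Y(p)=\lambda(p)p^{-1/2}+O(1/p),\qquad\mathbb E_f\mathbb Y(p)^2=1+O(1/p).\tag{5.2}$$

**Proposition 5.1.** *Let $\Psi\in C_c^\infty((0,\infty))$ be non-negative and non-zero. There is a constant $c_f>0$ such that, for $\ell\le X^{1/50}$,*
$$\sum_{d\in\mathcal D}\Psi\Big(\frac dX\Big)\Big(\frac d\ell\Big)L(\tfrac12,f\otimes\chi_d)=c_fX\,\mathbb E_f\mathbb Y(\ell)+O(X^{24/25}).$$

*Proof.* Sum $\Psi(m/X)(\frac m\ell)\mathcal A(m)$ over all $m\equiv a\pmod Q$, with the weight $\sum_{b^2\mid m}\mu(b)$. Put $B=X^{1/20}$.

*Large $b$.* For $b>B$, write $m=dc^2$ with $d$ square-free, so that $b\mid c$. By (4.8) and Cauchy–Schwarz, these terms contribute
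$$\ll\sum_{c>B}\tau(c)^3c^{-2}X\log X\ll X^{1+\varepsilon}/B.$$

*Small $b$.* For $b\le B$ we must have $(b,Qn\ell)=1$. Poisson summation in $m/b^2$ modulo $Qn\ell$ turns the $b$-th term into
$$\frac{\mu(b)X}{b^2Q}\sum_k\sum_{(n,b)=1}\frac{\lambda(n)\,\sigma_{k,b}(n\ell)\,G_k^*(n\ell)}{n\sqrt\ell}\int\Psi(x)V\Big(\frac n{Xx}\Big)e\Big(\frac{-kXx}{b^2Qn\ell}\Big)dx.$$
Here $\sigma_{k,b}(n)=\epsilon_n(\frac Qn)e(ka\,\overline{b^2n}/Q)$, the bar denoting an inverse modulo $Q$. This function has modulus 1 and period $Q$.

*The terms $k\ne0$.* Up to a negligible error, we may assume $|k|\le b^2\ell X^{2\varepsilon}$ and restrict $n$ to smooth dyadic ranges $n\asymp Y$ with $X^{1-\varepsilon}/(b^2\ell)\le Y\le X^{1+\varepsilon}$. The integral has bounded derivatives under $n\partial_n$.

Expand $\sigma_{k,b}$ in Dirichlet characters $\psi$ modulo $Q$. By the properties of $G_k$, the series
$$\sum_{(n,b)=1}\lambda(n)\psi(n)G_k^*(n\ell)n^{-s}$$
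equals $L(s,f\otimes\psi(\frac k\cdot))$ times an Euler product that is holomorphic and $\ll\ell^{1/2}X^\varepsilon$ for $\Re s\ge3/4$.

Mellin inversion on $\Re s=3/4$ and convexity bound each dyadic sum over $n$ by $X^\varepsilon Y^{-1/4}|k|^{1/2}$. After renaming $\varepsilon$, the total is
$$\ll X^\varepsilon\sum_{b\le B}\frac X{b^2}(b^2\ell)^{3/2}\Big(\frac{b^2\ell}X\Big)^{1/4}\ll X^{3/4+\varepsilon}B^{5/2}\ell^{7/4}\ll X^{0.92}.$$

*The term $k=0$.* Now $n\ell$ is a square, and $\sigma_{0,b}(n\ell)=1$. Completing the sum over $b$ costs $O(X^{1+\varepsilon}/B)$ and gives
$$\frac XQ\prod_p(1-p^{-2})\int\Psi(x)\sum_n\frac{\lambda(n)}{\sqrt n}\,\mathbb E\,\mathbb Y(n\ell)\,V\Big(\frac n{Xx}\Big)dx.$$
The series
$$\mathcal L_\ell(s)=\sum_n\frac{\lambda(n)\,\mathbb E\,\mathbb Y(n\ell)}{n^s}=\prod_p\mathbb E\big[L_p(s,\mathbb Y(p))\mathbb Y(p)^{\operatorname{ord}_p\ell}\big]$$
equals $L(2s,\mathrm{sym}^2f)$ times a product that converges absolutely and is $\ll X^\varepsilon$ for $\Re s\ge1/3$. Moving the contour in $V$ to $\Re s=-1/6$ shows that the sum over $n$ is $V_0\mathcal L_\ell(\frac12)+O(X^{-1/6+\varepsilon})$.

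Finally, $\mathcal L_\ell(\frac12)=\mathcal L_1(\frac12)\mathbb E_f\mathbb Y(\ell)$. We have $\mathcal L_1(\frac12)>0$, because $L(1,\mathrm{sym}^2f)$ and all the local factors are positive. ∎

## 6. Proof of Theorem B

The first and second moments of $L_1(d)$ are dominated by different $d$. We restrict to a set on which the prime sums $\mathcal P_y(d)$ grow at a prescribed rate, and apply Cauchy–Schwarz there.

The use of truncated exponentials follows Radziwiłł–Soundararajan [RaS]. Constraining prime sums at every scale is familiar from work on maxima of $\zeta$, such as [ABR]. We use $L_i(d)\ge0$, proved in [Gu].

The quantities $\lambda,v,\mathcal P_y,B_H,V$ now refer to $f=f_1$. Put
$$\alpha=2-\sqrt2,\qquad\beta=1-\alpha,\qquad\text{so that}\quad\beta^2=\alpha^2/2=\theta.$$
Put
$$U=\log\log X,\qquad J=2\lceil U^2\rceil,\qquad z=X^{1/U^3}.$$
Let $\mathcal H$ be the set of numbers $H=2^\nu U^4\le\log X$ with $\nu\ge0$ an integer. Put $y_H=e^{H/U^3}\le z$. The set $\mathcal Y=\{y_H:H\in\mathcal H\}\cup\{z\}$ has $O(U)$ elements, and $v(z)=U+o(U)$. Define
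$$\mathcal S=\big\{d\in\mathcal D\cap[X,2X]:\ |\mathcal P_y(d)-\alpha v(y)|\le U^{2/3}\ \text{ for all }y\in\mathcal Y\big\}.$$

We shall prove three estimates:
$$\sum_{d\in\mathcal S}L_1(d)\ge X(\log X)^{-\theta/2+o(1)},\tag{I}$$
$$\sum_{d\in\mathcal S}\Big(1+\sum_{i\ge2}L_i(d)\Big)\le X(\log X)^{-\theta+o(1)},\tag{II}$$
$$\sum_{d\in\mathcal S}L_1(d)^2\le X(\log X)^{o(1)}.\tag{III}$$

These imply the theorem. Let $\mathcal G\subset\mathcal S$ be the set where the inequality of Theorem B holds. By (II), the sum of $L_1(d)$ over $\mathcal S\setminus\mathcal G$ is at most $X(\log X)^{1/12-\theta+o(1)}$. Since $1/12<\theta/2$, estimate (I) remains true with $\mathcal G$ in place of $\mathcal S$. Cauchy–Schwarz and (III) then give $|\mathcal G|\ge X(\log X)^{-\theta+o(1)}$.

### Truncated exponentials

Put $E(x)=\sum_{\nu\le J}x^\nu/\nu!$. Since $J$ is even, $E>0$ on $\mathbb R$. Also $E(x)\le e^{|x|}$ and
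$$|E(x)-e^x|\le e^{-J}e^{3|x|}.\tag{6.1}$$
In particular, $E(x)\sim e^x$ for $x=O(U)$.

Call $R(m)=b_0+\sum_{p\le z}b_p(\frac mp)p^{-1/2}$ *admissible* if its coefficients are real, $b_0=O(U)$ and $b_p=O(1)$. By (5.2) and independence,
$$\mathbb E_{f_i}e^{R(\mathbb Y)}\asymp\exp\Big(b_0+\sum_{p\le z}\frac{b_p\lambda_{f_i}(p)+b_p^2/2}p\Big).\tag{6.2}$$

Let $R,R'$ be admissible. Then $E(R(m))E(R'(m))$ is a linear combination of symbols $(\frac m\ell)$ with $\ell\le z^{2J}=X^{o(1)}$. Its coefficients have absolute sum at most $X^{o(1)}$.

Apply Proposition 5.1 term by term. By (6.1) and (6.2), removing the truncations changes the expectation by at most $e^{-J+O(U)}$. Hence
$$\sum_{d\in\mathcal D}\Psi\Big(\frac dX\Big)L_i(d)E(R(d))E(R'(d))\asymp X\,\mathbb E_{f_i}e^{R(\mathbb Y)+R'(\mathbb Y)}.\tag{6.3}$$

### Proof of (I)

Take $\Psi\le1_{[1,2]}$, $R=-\beta\mathcal P_z$ and $R'=0$. Then
$$\Sigma:=\sum_{d\in\mathcal D}\Psi(d/X)L_1(d)E(-\beta\mathcal P_z(d))\asymp Xe^{(\beta^2/2-\beta)v(z)}.$$

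Put $\delta=U^{-1/3}$. For $y\in\mathcal Y$, put $R'_\pm=\pm\delta(\mathcal P_y-\alpha v(y))$. If $d$ violates the condition at $y$, then $E(R'_+(d))+E(R'_-(d))\gg e^{U^{1/3}}$.

On the other hand, inserting $R'_\pm$ in (6.3) changes the exponent in (6.2) by
$$\big(\pm\delta(1-\beta-\alpha)+\delta^2/2\big)v(y)=\delta^2v(y)/2\le U^{1/3}/2+O(1).$$
So all the $d\notin\mathcal S$ together contribute $\ll Ue^{-U^{1/3}/2}\,\Sigma=o(\Sigma)$.

On $\mathcal S$ we have $E(-\beta\mathcal P_z(d))=e^{-\alpha\beta U+o(U)}$. Since $\beta^2/2-\beta+\alpha\beta=-\theta/2$, estimate (I) follows.

### Proof of (II)

Take $\Psi\ge1_{[1,2]}$. For $i\ge2$ we have $\sum_{p\le z}\lambda(p)\lambda_{f_i}(p)/p=O(1)$. So (6.2) and (6.3) give
$$\sum_{d\in\mathcal S}L_i(d)E(\alpha\mathcal P_z(d))\ll Xe^{\alpha^2v(z)/2}.$$
For $n\le X$ and $M=2X$, only $k=0$ occurs in (4.4). Hence also
$$\sum_{d\in\mathcal S}E(\alpha\mathcal P_z(d))\le2X\check\Phi(0)\,\mathbb E\,E(\alpha\mathcal P_z(\mathbb X))\ll Xe^{\alpha^2v(z)/2}.$$
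On $\mathcal S$ we have $E(\alpha\mathcal P_z(d))=e^{\alpha^2U+o(U)}$. Since $\alpha^2/2=\theta$, estimate (II) follows.

### Proof of (III)

For $x\ge0$, the sum $\sum_{H\in\mathcal H}W_H(x)$ telescopes to $\omega((\log X-x)/U^4)$. So for $d\in\mathcal S$,
$$L_1(d)=V_0\sum_{H\in\mathcal H}B_H(d)+S(d;W_d^*),\qquad W_d^*(x)=V\Big(\frac{e^x}d\Big)-V_0\,\omega\Big(\frac{\log X-x}{U^4}\Big).\tag{6.4}$$
By (5.1), the function $W_d^*$ and each of its derivatives are $\ll\min(1,e^{(2U^4-|x-\log X|)/4})$. Thus (4.8) gives
$$\sum_{d\in\mathcal S}|S(d;W_d^*)|^2\ll XU^8.\tag{6.5}$$

Fix $H\in\mathcal H$ and put $y=y_H$. By the definition of $\mathcal S$ and positivity,
$$\sum_{d\in\mathcal S}B_H(d)^2\ll e^{\sqrt2\alpha v(y)+\sqrt2U^{2/3}}\sum_{m\in\mathbb Z}\Phi\Big(\frac m{2X}\Big)B_H(m)^2E(-\sqrt2\,\mathcal P_y(m)).\tag{6.6}$$
The last factor is a linear combination of symbols $(\frac m\ell)$ with $\ell\le y^J$. Its coefficients have absolute sum at most $y^{2J}$.

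Expand both factors $B_H$ by (4.2). We have $W_H^\sharp(u,t)\ll\langle t\rangle^{-40}$, and $W_H^\sharp(u,t)=0$ for $u>\log X-H+1$. By Lemma 4.1 and Proposition 4.3, the sum over $m$ equals
$$2X\check\Phi(0)\,\mathbb E\big[B_H(\mathbb X)^2E(-\sqrt2\,\mathcal P_y(\mathbb X))\big]+O(y^{4J}Xe^{-H}).$$
Since $y^{4J}=e^{O(H/U)}$, the error is $O(Xe^{-H/2})$. This is negligible because $H\ge U^4$.

Use (6.1) and Lemma 4.2(b) with $b=-\sqrt2$ and $b=\pm3\sqrt2$. The expectation is
$$\ll He^{(1-2\sqrt2)v(y)}+e^{-J+O(U)}\ll He^{(1-2\sqrt2)v(y)}.$$
Now $\sqrt2\alpha+1-2\sqrt2=-1$, and $He^{-v(y)}\asymp U^3$. So (6.6) becomes
$$\sum_{d\in\mathcal S}B_H(d)^2\ll XU^3e^{\sqrt2U^{2/3}}.$$
There are $O(U)$ values of $H$. Together with (6.4) and (6.5), this proves (III). The proofs of Theorems B and A are complete. ∎
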